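\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Mo}{\mathcal M}
\newcommand{\dmu}{\,\mathrm d\mu}
\newcommand{\dga}{\,\mathrm d\gamma}

\title{On the splitting and rigidity of generalized cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Fang and Li that a cylinder
$N\times\R^d$ over a rigid compact Einstein manifold is isolated among Ricci
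shrinkers in the pointed Gromov--Hausdorff topology. An exact identity for
eigenfunctions of the drift Laplacian shows that every nearby shrinker splits
off $\R^d$, whether or not $N$ is rigid.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:introduction}

Ricci shrinkers are the gradient solitons that contract under the Ricci flow,
and they model its finite-time singularities~\cite{Per02}. They have not been
classified in any dimension above three. One can still study the local
structure of the space of all $n$-dimensional shrinkers, each pointed at a
minimum of its potential, in the pointed Gromov--Hausdorff
topology~\cite{LLW21}. The first question is which points of this space are
isolated.

For a compact shrinker this is a problem in deformation theory; see
Podest\`a--Spiro~\cite{PS15} and Kr\"oncke~\cite{Kro16}. For a noncompact one
there is a further difficulty, since pointed closeness says nothing about the
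geometry far from the base point.

Li--Wang~\cite{LW24} proved that $\mathbb S^{n-1}\times\R$ is rigid, by
improvement of symmetry. Colding--Minicozzi~\cite{CM25} treated all round
cylinders, and Bamler--Lai~\cite{BL26} later reproved this through their
PDE--ODI principle. Li--Zhang~\cite{LZ23} allowed $H$-stable Einstein factors
with an obstruction of order three. Finally, Fang--Li~\cite{FL26} obtained the
result for every rigid compact Einstein factor. The proofs
in~\cite{CM25,LZ23,FL26} fix a gauge, establish a nonlinear estimate on the
model, and iterate a contraction--extension scheme on growing domains. In this
paper we prove the theorem of Fang--Li without any of these steps.

By a \emph{Ricci shrinker} we mean a complete connected triple $(M^n,g,f)$ with
\begin{equation}
 \Ric_g+\nabla^2f=\tfrac12g,\qquad \mathrm R_g+|\nabla f|^2=f.
 \label{eq:shrinker}
\end{equation}
The second equation only fixes the additive constant in $f$. The normalization
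by weighted volume in~\cite{FL26} chooses another constant, which affects
neither the metric nor the minimum points of $f$.

Let $(N^m,g_N)$ be a closed connected manifold of positive dimension with
$\Ric_{g_N}=\frac12g_N$; in particular $m\ge2$. For $d\ge1$ and $p_N\in N$, put
$n=m+d$ and
\[
 (\bar M,\bar g)=(N\times\R^d,g_N+g_E),\qquad
 \bar f=\frac m2+\frac{|x|^2}{4},\qquad \bar p=(p_N,0).
\]
We call $N$ \emph{rigid} if $(g_N,\frac m2)$ has a $C^\infty$ neighborhood in
which every shrinker $(g',f')$ on $N$ has $g'$ isometric to $g_N$. Isolation
among normalized compact shrinkers, in a H\"older or in the Gromov--Hausdorff
topology, implies this property.

\begin{theorem}[Pointed rigidity, {\cite[Theorem~1.1]{FL26}}]
\label{thm:rigidity}
If $(N,g_N)$ is rigid, there is an $\epsilon>0$ with the following property.
Every Ricci shrinker $(M^n,g,f)$ satisfying
\begin{equation}
 d_{\mathrm{pGH}}\bigl((M,g,p),(\bar M,\bar g,\bar p)\bigr)<\epsilon
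 \label{eq:close}
\end{equation}
at a minimum point $p$ of $f$ is isometric to $(\bar M,\bar g)$.
\end{theorem}

We deduce it from a stronger statement, in which $N$ need not be rigid.

\begin{theorem}[Pointed splitting]
\label{thm:splitting}
For every $C^\infty$ neighborhood $\mathcal U$ of $(g_N,\frac m2)$ there is an
$\epsilon>0$ with the following property. Every Ricci shrinker $(M^n,g,f)$
satisfying \eqref{eq:close} at a minimum point $p$ of $f$ is isometric,
together with its potential, to
\[
 \bigl(N\times\R^d,\ g'+g_E,\ f'+\tfrac14|x|^2\bigr)
\]
for some shrinker $(g',f')\in\mathcal U$.
\end{theorem}

The main ingredient is an identity that holds on every shrinker. For a nonzero
tensor field $S\in L^2(e^{-f}\mathrm dV_g)$, define its \emph{moment} by
\begin{equation}
 \Mo(S)=\frac{\int_Mf\,|S|^2e^{-f}\,\mathrm dV_g}
             {\int_M|S|^2e^{-f}\,\mathrm dV_g}.
 \label{eq:moment}
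\end{equation}
If $u$ is an eigenfunction of $-\Delta_f$ with eigenvalue $\lambda>\frac12$,
then Theorem~\ref{thm:identity} gives
\begin{equation}
 (1-\lambda)\,\Mo(u)+\lambda\,\Mo(\nabla^2u)=\frac n2.
 \label{eq:intro-identity}
\end{equation}
A shrinker close to $\bar M$ has $d$ eigenvalues close to $\frac12$, and it
splits off $\R^d$ if they all equal $\frac12$. Suppose that one of them is
larger, along a sequence of shrinkers converging to $\bar M$. After
normalization in $L^2$, the eigenfunctions converge to a linear function, whose
moment is $\frac n2+1$. Their Hessians, normalized separately, converge to an
eigentensor on $\bar M$, whose moment is at least $\frac n2$. This contradicts
\eqref{eq:intro-identity}. The geometry far from the base point never has to be
estimated: both terms in \eqref{eq:intro-identity} are integrals of nonnegative
functions, so the distant region contributes with the favorable sign.

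Several ideas come from earlier work. Splitting at the eigenvalue $\frac12$ is
due to Cheng--Zhou~\cite{CZ17}. Colding--Minicozzi~\cite{CM25} used
eigenfunctions with eigenvalue near $\frac12$, and the elliptic equation for
their Hessians, to propagate almost splitting; see also~\cite{LZZ24} for almost
rigidity of these eigenvalues. Our weight was suggested by the radial test of
Fang--Li~\cite{FL26}, who pair the second variation of the shrinker equation
with $(|x|^2-2d)g_N$. We observe that $|x|^2-2d=4(\bar f-\frac n2)$, and that
$f-\frac n2$ is an exact eigenfunction on every shrinker. Testing the Bochner
formula against it requires no comparison with the model. Apart from basic
facts about shrinkers, the only outside input is the smooth convergence theorem
of Li--Li--Wang~\cite{LLW21}, which is also the starting point
of~\cite{LW24,LZ23}. Fang--Li prove a separate theorem for finite quotients of
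$\bar M$. We do not treat it here, because linear functions need not descend to
a quotient.

Section~\ref{sec:weighted} proves \eqref{eq:intro-identity} and computes
moments on the cylinder. Section~\ref{sec:global} carries out the limiting
argument and proves Theorems~\ref{thm:rigidity} and~\ref{thm:splitting}.

\section{Weighted analysis on Ricci shrinkers}
\label{sec:weighted}

\subsection{Weighted operators and commutation formulas}

Let $(M^n,g,f)$ be a Ricci shrinker and let $p$ be a minimum point of $f$. Set
$\mathrm d\mu=e^{-f}\mathrm dV_g$, and write $\|\cdot\|$ for the norm of
$L^2=L^2(\mathrm d\mu)$. The drift Laplacian on tensors is
$\Delta_f=\Delta-\nabla_{\nabla f}$. On symmetric $2$-tensors we also use
$\mathcal L_f=\Delta_f+2\Rm$, where $(\Rm h)_{ij}=R_{ikjl}h^{kl}$ and
$\Rm g=\Ric$.

The scalar curvature is nonnegative~\cite{Che09}, so \eqref{eq:shrinker} gives
\begin{equation}
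 0\le|\nabla f|^2\le f,\qquad \Delta_ff=\frac n2-f.
 \label{eq:potential}
\end{equation}
By \cite{CZ10} and \cite[Lemma~2.1]{HM11}, the potential is proper, with
\begin{equation}
 f\ge\tfrac14\bigl(d_g(p,\cdot)-5n\bigr)_+^2.
 \label{eq:proper}
\end{equation}
The operator $-\Delta_f$ on functions has discrete spectrum
$0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ in $L^2$, with smooth
eigenfunctions; see~\cite{HN14,CZ17}.

Every smooth function $u$ satisfies the pointwise identities
\begin{equation}
 \Delta_f\nabla u=\nabla\bigl(\Delta_fu+\tfrac12u\bigr),\qquad
 \mathcal L_f\nabla^2u=\nabla^2(\Delta_fu+u);
 \label{eq:commutation}
\end{equation}
see~\cite{CM25}. The first is the weighted Bochner formula. The second is the
soliton form of the commutation of $\nabla^2$ with the Lichnerowicz heat
operator along a Ricci flow. Indeed, on the self-similar flow that rule reads
$(\Delta_L-L_{\nabla f})\nabla^2u=\nabla^2\Delta_fu$, where $L$ is the Lie
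derivative, and $\Delta_L-L_{\nabla f}=\mathcal L_f-1$ by \eqref{eq:shrinker}.

\subsection{The moment identity}

The next lemma is a pair of integrations by parts. We include the cutoff
argument because no curvature bound is assumed.

\begin{lemma}
\label{lem:parts}
Let $S\in L^2$ be a smooth tensor field with $\Delta_fS=-\kappa S$ for some
$\kappa\in\R$. Then $(1+f)(|S|^2+|\nabla S|^2)$ is $\mu$-integrable, and
\begin{align}
 \int_M|\nabla S|^2\dmu&=\kappa\int_M|S|^2\dmu,
 \label{eq:parts0}\\
 \int_M\Bigl(f-\frac n2\Bigr)|\nabla S|^2\dmu
 &=\Bigl(\kappa-\frac12\Bigr)\int_M\Bigl(f-\frac n2\Bigr)|S|^2\dmu.
 \label{eq:parts1}
\end{align}
\end{lemma}

\begin{proof}
Since $\Delta_f|S|^2=2|\nabla S|^2-2\kappa|S|^2$, every
$\zeta\in C_c^\infty(M)$ satisfies
\begin{equation}
 2\int_M\zeta|\nabla S|^2\dmu=\int_M(\Delta_f\zeta+2\kappa\zeta)|S|^2\dmu.
 \label{eq:test}
\end{equation}
Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and
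$\chi=0$ on $[2,\infty)$. For $A\ge1$ put $\chi_A=\chi(f/A)$. These functions
have compact support and increase to $1$ as $A\to\infty$. By
\eqref{eq:potential},
\[
 |\nabla\chi_A|+|\langle\nabla f,\nabla\chi_A\rangle|+|\Delta_f\chi_A|\le C
\]
with $C$ independent of $A$, and the left side vanishes where $f<A$. Take
$\zeta=\chi_A$ in \eqref{eq:test}. Monotone convergence on the left and
dominated convergence on the right give \eqref{eq:parts0}.

We next recall a standard weighted inequality. For a compactly supported tensor
field $W$, \eqref{eq:potential} gives
\[
 \int_M\Bigl(f-\frac n2\Bigr)|W|^2\dmu
 =\int_M\langle\nabla f,\nabla|W|^2\rangle\dmu
 \le\frac12\int_Mf|W|^2\dmu+2\|\nabla W\|^2,
\]
and hence $\int_Mf|W|^2\dmu\le n\|W\|^2+4\|\nabla W\|^2$. For $W=\chi_AS$ the
right side is bounded independently of $A$. Therefore
$\int_Mf|S|^2\dmu<\infty$.

Finally, take $\zeta=f\chi_A$ in \eqref{eq:test}. Then
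$|\Delta_f\zeta|\le C(1+f)$ and $\Delta_f\zeta\to\frac n2-f$ pointwise. The
same two convergence theorems give
\[
 2\int_Mf|\nabla S|^2\dmu
 =\int_M\Bigl(\frac n2-f+2\kappa f\Bigr)|S|^2\dmu<\infty.
\]
Subtracting $n$ times \eqref{eq:parts0} and dividing by two proves
\eqref{eq:parts1}.
\end{proof}

\begin{theorem}
\label{thm:identity}
Let $u\in L^2$ be a nonconstant smooth function with $\Delta_fu=-\lambda u$.
Then $\lambda\ge\frac12$, with equality if and only if $\nabla^2u=0$. If
$\lambda>\frac12$, then $\nabla^2u\in L^2$, the moments of $u$ and $\nabla^2u$
are finite, and
\begin{equation}
 (1-\lambda)\,\Mo(u)+\lambda\,\Mo(\nabla^2u)=\frac n2.
 \label{eq:identity}
\end{equation}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:parts} to $S=u$ with $\kappa=\lambda$. This shows that
$\lambda>0$ and $\nabla u\in L^2$. By \eqref{eq:commutation}, the lemma then
applies to $S=\nabla u$ with $\kappa=\lambda-\frac12$. Combining the two
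applications, we obtain
\begin{align*}
 \int_M|\nabla^2u|^2\dmu&=\lambda\Bigl(\lambda-\frac12\Bigr)\int_Mu^2\dmu,\\
 \int_M\Bigl(f-\frac n2\Bigr)|\nabla^2u|^2\dmu
 &=(\lambda-1)\Bigl(\lambda-\frac12\Bigr)\int_M\Bigl(f-\frac n2\Bigr)u^2\dmu.
\end{align*}
The first equation proves the first assertion. If $\lambda>\frac12$, dividing
the second equation by the first gives
\[
 \Mo(\nabla^2u)-\frac n2=\frac{\lambda-1}{\lambda}\Bigl(\Mo(u)-\frac n2\Bigr),
\]
which is \eqref{eq:identity}.
\end{proof}

\subsection{Moments on generalized cylinders}

On $\R^d$ put $f_E=|x|^2/4$ and $\mathrm d\gamma=e^{-f_E}\mathrm dx$. The
$L^2(\mathrm d\gamma)$ eigenspaces of $\Delta_{f_E}$ are the mutually
orthogonal spaces $\mathcal H_k$ of Hermite polynomials of degree $k\ge0$, with
eigenvalue $-k/2$. For $\varphi\in\mathcal H_k$, the eigenvalue equation reads
$x\cdot\nabla\varphi=k\varphi+2\Delta\varphi$. The polynomial $\Delta\varphi$
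has lower degree, so it is orthogonal to $\varphi$. Integration by parts
therefore gives
\begin{equation}
 \int_{\R^d}\Bigl(\frac{|x|^2}4-\frac d2\Bigr)\varphi^2\dga
 =\int_{\R^d}\varphi\,(x\cdot\nabla\varphi)\dga
 =k\int_{\R^d}\varphi^2\dga.
 \label{eq:hermite}
\end{equation}

\begin{lemma}
\label{lem:cylinder}
On $(\bar M,\bar g,\bar f)$, let $u$ be a function and $T$ a symmetric
$2$-tensor, both smooth, nonzero and in $L^2$.
\begin{enumerate}
\item[\textup{(i)}] If $\Delta_{\bar f}u=-\frac12u$, then $\Mo(u)=\frac n2+1$.
\item[\textup{(ii)}] If $\mathcal L_{\bar f}T=cT$ for some $c\in\R$, then
$\Mo(T)\ge\frac n2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\bar f-\frac n2=\frac{|x|^2}4-\frac d2$.

(i) Theorem~\ref{thm:identity} gives $\nabla^2u=0$. Hence $u$ is harmonic, and
so constant, on each slice $N\times\{x\}$. Thus $u\in\mathcal H_1$, and
\eqref{eq:hermite} applies with $k=1$.

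(ii) The bundle $S^2T^*\bar M$, its connection, and the symmetric endomorphism
$\Rm$ are all pulled back from the bundle $E=S^2(T^*N\oplus\R^d)$ over $N$.
Hence
\[
 \mathcal L_{\bar f}=\mathcal L_N+\Delta_{f_E},
\]
where $\mathcal L_N=\Delta_N+2\Rm$ is a self-adjoint elliptic operator on $E$.
Choose an orthonormal basis $\{\eta_a\}$ of $L^2(N;E)$ with
$\mathcal L_N\eta_a=c_a\eta_a$, and put
\[
 \varphi_a(x)=\int_N\langle T(\cdot,x),\eta_a\rangle\,\mathrm dV_{g_N}.
\]
Each $\varphi_a$ is smooth, lies in $L^2(\mathrm d\gamma)$, and satisfies
$\Delta_{f_E}\varphi_a=(c-c_a)\varphi_a$. It therefore belongs to some
$\mathcal H_k$, and \eqref{eq:hermite} gives
\[
 \int_{\R^d}\frac{|x|^2}4\,\varphi_a^2\dga\ge\frac d2\int_{\R^d}\varphi_a^2\dga.
\]
Sum over $a$, using
$\sum_a\varphi_a(x)^2=\int_N|T(\cdot,x)|^2\,\mathrm dV_{g_N}$. This yields
$\Mo(T)\ge\frac m2+\frac d2$.
\end{proof}

\section{Global rigidity}
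\label{sec:global}

Throughout this section, $(M_i^n,g_i,f_i)$ are Ricci shrinkers, $p_i$ is a
minimum point of $f_i$, and
\begin{equation}
 d_{\mathrm{pGH}}\bigl((M_i,g_i,p_i),(\bar M,\bar g,\bar p)\bigr)\longrightarrow0.
 \label{eq:sequence}
\end{equation}

\subsection{Smooth convergence}

We use the following known result. Its first assertion is due to
Li--Li--Wang~\cite{LLW21}.

\begin{proposition}
\label{prop:smooth}
After passing to a subsequence, there are open sets $\Omega_i$ exhausting
$\bar M$ and embeddings $\psi_i:\Omega_i\to M_i$ such that $\psi_i(\bar p)=p_i$
and $\psi_i^*g_i\to\bar g$ in $C^\infty_{\mathrm{loc}}$. Moreover,
$\psi_i^*f_i\to\bar f$ in $C^\infty_{\mathrm{loc}}$, and for each $A>0$ there
is a compact set $K_A\subset\bar M$ with $\{f_i\le A\}\subset\psi_i(K_A)$ for
all large $i$.
\end{proposition}

\begin{proof}
Since the limit is a smooth manifold of the same dimension $n$, the entropies
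of the $M_i$ are bounded below by \cite[Proposition~5.8]{LLW21}. Under such a
bound, \cite[Theorem~1.1]{LLW21} improves pointed Gromov--Hausdorff convergence
to smooth Cheeger--Gromov convergence on the regular part of the limit, which
here is all of $\bar M$. These two results are combined in the same way in
\cite[Section~2]{LW24}. They are stated for $n\ge4$. For $n=3$, apply them to
$M_i\times\R$. This bounds the curvature of $M_i$ and its derivatives on balls
of fixed radius about $p_i$, and bounds the volume of $B(p_i,1)$ from below, so
the Cheeger--Gromov compactness theorem applies.

By \eqref{eq:shrinker}, we have
\[
 \nabla^2f_i=\tfrac12g_i-\Ric_{g_i},\qquad \mathrm df_i(p_i)=0,\qquad
 f_i(p_i)=\mathrm R_{g_i}(p_i).
\]
Thus $\psi_i^*f_i$ is locally bounded in every $C^k$. Each subsequential limit
has the same Hessian as $\bar f$ and the same value and differential at
$\bar p$, so it equals $\bar f$. Finally, \eqref{eq:proper} places
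$\{f_i\le A\}$ in the closed ball of radius $r=2\sqrt A+5n$ about $p_i$. For
large $i$, this ball lies in $\psi_i(K_A)$, where $K_A$ is the closed ball of
radius $2r$ about $\bar p$.
\end{proof}

We pass to this subsequence from now on.

\subsection{The first \texorpdfstring{$d$}{d} eigenvalues}

\begin{proposition}
\label{prop:eigenvalues}
For all large $i$, we have $\lambda_1(M_i)=\cdots=\lambda_d(M_i)=\frac12$.
\end{proposition}

\begin{proof}
Write $\nu_i=\lambda_d(M_i)$. By Theorem~\ref{thm:identity},
$\frac12\le\lambda_1(M_i)\le\nu_i$, so it suffices to show that $\nu_i=\frac12$
for large $i$.

We first check that $\nu_i\to\frac12$. On $\bar M$, the affine function
$a+b\cdot x$ has Rayleigh quotient $|b|^2/(a^2+2|b|^2)\le\frac12$. Given
$\delta>0$, multiply these functions by $\chi(\bar f/A)$ with $A$ large. This
gives a $(d+1)$-dimensional subspace of $C_c^\infty(\bar M)$ on which the
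Rayleigh quotient is at most $\frac12+\delta$. Transplanting it to $M_i$ by
$\psi_i$ and using the min--max principle, we obtain
$\limsup_i\nu_i\le\frac12+\delta$.

Suppose now that $\frac12<\nu_i\le\frac34$ along a subsequence. Let $u_i$ be an
eigenfunction for $\nu_i$ with $\|u_i\|=1$. Its Hessian is nonzero by
Theorem~\ref{thm:identity}, so we may set $T_i=\nabla^2u_i/\|\nabla^2u_i\|$. By
\eqref{eq:commutation} and \eqref{eq:identity},
\begin{gather}
 \Delta_{f_i}u_i=-\nu_iu_i,\qquad \mathcal L_{f_i}T_i=(1-\nu_i)T_i,
 \label{eq:equations}\\
 (1-\nu_i)\,\Mo(u_i)+\nu_i\,\Mo(T_i)=\frac n2.
 \label{eq:identity-i}
\end{gather}
Moments are nonnegative, so \eqref{eq:identity-i} bounds both $\Mo(u_i)$ and
$\Mo(T_i)$ by $2n$.

Let $S_i$ stand for either $u_i$ or $T_i$. The pullbacks $\psi_i^*S_i$ are
locally bounded in $L^2$. By \eqref{eq:equations}, they solve linear elliptic
systems whose coefficients converge in $C^\infty_{\mathrm{loc}}$. Interior
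estimates give a subsequence along which $\psi_i^*S_i\to S$ in
$C^\infty_{\mathrm{loc}}$, and $\|S\|\le1$ by Fatou's lemma. No mass is lost in
this limit. Indeed, the moment bound gives
\[
 \int_{\{f_i>A\}}|S_i|^2e^{-f_i}\,\mathrm dV_{g_i}\le\frac{2n}A,
\]
and $\{f_i\le A\}\subset\psi_i(K_A)$ for large $i$. Hence $\|S\|^2\ge1-2n/A$
for every $A$, and $\|S\|=1$. Since $f_i\ge0$, Fatou's lemma also gives
$\Mo(S)\le\liminf_i\Mo(S_i)$.

We have obtained a function $u$ and a symmetric $2$-tensor $T$ on $\bar M$,
both of norm one, with $\Delta_{\bar f}u=-\frac12u$ and
$\mathcal L_{\bar f}T=\frac12T$. Letting $i\to\infty$ in \eqref{eq:identity-i}
gives
\[
 \Mo(u)+\Mo(T)\le n.
\]
But Lemma~\ref{lem:cylinder} gives $\Mo(u)+\Mo(T)\ge n+1$, a contradiction.
\end{proof}

\subsection{Splitting and the compact factor}

\begin{proof}[Proof of Theorem~\ref{thm:splitting}]
If the theorem fails for some $\mathcal U$, there is a sequence of
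counterexamples satisfying \eqref{eq:sequence}. Pass to the subsequence of
Proposition~\ref{prop:smooth}, and let $i$ be large.

By Proposition~\ref{prop:eigenvalues} and Theorem~\ref{thm:identity}, $M_i$
carries $d$ linearly independent eigenfunctions with eigenvalue $\frac12$ and
zero Hessian. Their gradients are parallel and linearly independent, so we may
take them orthonormal. As in~\cite{CZ17}, the resulting map $U_i:M_i\to\R^d$ is
the projection of an isometric splitting
\[
 M_i=N_i\times\R^d,\qquad N_i=U_i^{-1}(0),
\]
with $N_i$ connected. The eigenvalue equation reduces to
$2\langle\nabla f_i,\nabla U_i\rangle=U_i$. Hence
$f_i=f_i|_{N_i}+\frac14|U_i|^2$, the restriction of $(g_i,f_i)$ to $N_i$ is a
shrinker, and $U_i(p_i)=0$.

It remains to identify $N_i$. The components of $U_i$ have orthonormal parallel
gradients and vanish at $p_i$. A subsequence of $U_i\circ\psi_i$ therefore
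converges in $C^\infty_{\mathrm{loc}}$ to a map on $\bar M$ with the same
properties. Its components are constant on the slices $N\times\{x\}$, so it is
the projection $x$ followed by an orthogonal map. After composing each $U_i$
with the inverse of that map, we have $U_i\circ\psi_i\to x$.

For large $i$ and every $q\in N$, the map $x\mapsto x-U_i(\psi_i(q,x))$ is then
a contraction of the closed unit ball of $\R^d$. Let $\xi_i(q)$ be its fixed
point. By the implicit function theorem, $\xi_i$ is smooth and $\xi_i\to0$ in
$C^\infty(N)$. Thus
\[
 \sigma_i(q)=\psi_i\bigl(q,\xi_i(q)\bigr)
\]
embeds the closed manifold $N$ in the connected manifold $N_i$ of the same
dimension, and so $\sigma_i:N\to N_i$ is a diffeomorphism. By
Proposition~\ref{prop:smooth},
$(\sigma_i^*g_i,\sigma_i^*f_i)\to(g_N,\frac m2)$ in $C^\infty(N)$. These
shrinkers lie in $\mathcal U$ for large $i$, contrary to the choice of the
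sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Apply Theorem~\ref{thm:splitting} to the neighborhood in the definition of
rigidity. Then $(M,g)$ is isometric to $(N,g')\times\R^d$, and $g'$ is
isometric to $g_N$.
\end{proof}

\begin{remark}
The Einstein condition can be relaxed. Let $(N^m,g_N,f_N)$ be a closed shrinker
normalized by \eqref{eq:shrinker}, let $p_N$ be a minimum point of $f_N$, and
put $\bar f=f_N+|x|^2/4$. In Lemma~\ref{lem:cylinder}, use $\Delta_{f_N}$ and
the measure $e^{-f_N}\mathrm dV_{g_N}$ on $N$. Part~(i) is unchanged, because
$f_N$ has weighted mean $\frac m2$ by \eqref{eq:potential}. Part~(ii) becomes
$\Mo(T)\ge\min f_N+\frac d2$. The contradiction in
Proposition~\ref{prop:eigenvalues} persists whenever $\min f_N>\frac m2-1$.
Both theorems therefore hold for every such $N$, with $(g_N,f_N)$ in place of
$(g_N,\frac m2)$.
\end{remark}

\end{document}
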